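\documentclass[10pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{bigtheorem}{Theorem}
\renewcommand{\thebigtheorem}{\Alph{bigtheorem}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\ub}{\mathbf u}
\newcommand{\ubar}{\overline{\mathbf u}}
\newcommand{\ab}{\mathbf a}
\newcommand{\cb}{\mathbf c}
\newcommand{\eb}{\mathbf e}
\newcommand{\gb}{\mathbf g}
\newcommand{\hb}{\mathbf h}
\newcommand{\kb}{\mathbf k}
\newcommand{\lb}{\mathbf l}
\newcommand{\nb}{\mathbf n}
\newcommand{\ssb}{\mathbf s}
\newcommand{\xb}{\mathbf x}
\newcommand{\yb}{\mathbf y}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fm}{\mathfrak m}
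\newcommand{\fn}{\mathfrak n}
\newcommand{\fs}{\mathfrak s}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\tphi}{\widetilde\phi}
\newcommand{\dd}{\,\mathrm d}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\dist}{dist}

\title{On joinings of time-changes of unipotent flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We classify the joinings between a time-change of a unipotent flow and a
homogeneous unipotent flow, on finite volume quotients of semisimple groups and
under a spectral gap assumption: either the time-change is measurably trivial,
or the two flows are disjoint. This holds for every integrable time-change if
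the homogeneous flow has no loosely Kronecker homogeneous factor, and with no
restriction on that flow if the time-change has polynomial deviations. We also
show that finite joinings between two time-changes are algebraic up to a
displacement along the orbits. These results extend the rigidity theorems of
Artigiani, Flaminio and Ravotti and of Lindenstrauss and Wei from isomorphisms
to joinings.
\end{abstract}

\section{Introduction}

\subsection{Unipotent flows and their joinings.}
Let $G$ be a connected semisimple linear Lie group, $\Gamma<G$ a lattice, and
$\mu$ the Haar probability measure on $M=\Gamma\backslash G$. A non-zero
nilpotent element $U$ of the Lie algebra $\fg$ generates the subgroup
$\ub^t=\exp(tU)$ and the \emph{unipotent flow} $\phi^t(x)=x\ub^t$. All unipotent
flows in this paper are ergodic. We also assume that $\Gamma$ meets the centre
of $G$ trivially, which can be arranged without changing $M$.

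A \emph{joining} of two probability preserving flows is an invariant measure of
the product flow whose marginals are the two given measures. The flows are
\emph{disjoint} if the product measure is their only joining. By Ratner's
theorem~\cite{Ra90,Ra91}, every ergodic invariant probability measure of a
unipotent flow is \emph{algebraic}: it is the $L$-invariant probability measure
on a closed orbit of a closed subgroup $L$. In particular, ergodic joinings of
unipotent flows are algebraic.

\subsection{Time-changes.}
Let $\alpha>0$ be an integrable function on $M$ with mean $1$. The
\emph{time-change} $\tphi$ is defined by
\[
  \tphi^{\,\xi(x,t)}(x)=x\ub^t,\qquad \xi(x,t)=\int_0^t\alpha(x\ub^r)\dd r,
\]
and it preserves $\alpha\mu$. It is \emph{trivial} if, for some measurable $f$,
\begin{equation}\label{eq:trivial}
  \xi(x,t)-t=f(x\ub^t)-f(x)\qquad\text{for a.e.\ $x$ and all $t$}.
\end{equation}
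In that case $x\mapsto x\ub^{f(x)}$ conjugates $\tphi$ to $\phi$. We say that
$\alpha$ has \emph{polynomial deviations} if there is $\eta>0$ such that
$\xi(x,t)=t+O_x(t^{1-\eta})$ as $t\to+\infty$, for a.e.\ $x$. The \emph{good}
time-changes of~\cite{AFR}, which are bounded above and below and have finite
Sobolev norm, have this property~\cite[\S2.1]{AFR}.

By the Jacobson--Morozov theorem, $U$ lies in a sub-algebra
$\fs\cong\mathfrak{sl}_2(\R)$, which gives an action of $\SL_2(\R)$ on $M$.
Following~\cite{NW}, we call $\phi$ \emph{splitting} if $\fs$ is an ideal of
$\fg$. The splitting flows are exactly the loosely Kronecker
ones~\cite{KVW,NW}. A \emph{homogeneous factor} of $\phi$ is the flow induced on
$\Gamma N\backslash G$, where $N\neq G$ is a connected normal subgroup, possibly
trivial, with $\Gamma N$ closed. If $\Gamma$ is irreducible, then $\phi$ has a
splitting homogeneous factor only if it is itself splitting.

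\subsection{Rigidity of time-changes.}
Ratner proved that isomorphisms~\cite{Ra86} and joinings~\cite{Ra87} of
sufficiently regular time-changes of horocycle flows are algebraic, up to a
displacement along the orbits.

For isomorphisms, the extension to other groups is now well understood. After
work of Tang on $\SO(n,1)$~\cite{Ta22}, Artigiani, Flaminio and
Ravotti~\cite{AFR} studied good time-changes on general semisimple quotients.
Their main theorem states that an isomorphism is algebraic up to a measurable
translation in the centraliser of the flow, provided that its renormalised graph
joinings do not converge to the product measure. They dispense with this proviso
for splitting flows on irreducible quotients. Lindenstrauss and Wei~\cite{LW}
proved rigidity for all integrable time-changes of non-splitting flows, when the
groups have no compact factors. Recently Nguyen and Wei~\cite{NW} proved it for
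factor maps between non-splitting flows on quotients of linear algebraic groups
which need not be semisimple.

The results on joinings known to us all require one of the two groups to be a
Lorentz group, and the time-change to be regular. Dong, Kanigowski and
Wei~\cite{DKW} showed that, on compact quotients, smooth time-changes of
horocycle flows are disjoint from non-splitting unipotent flows.
Tang~\cite{Ta23} considered a unipotent flow on a quotient of $\SO(n,1)$ and a
$C^1$ time-change of a second unipotent flow. He proved that a non-product
joining forces the time-change to be trivial, under a restriction on the weights
of the centraliser and assuming that certain transfer functions are integrable.

\subsection{Statement of results.}
For $i=1,2$, let $\phi_i$ be a unipotent flow on $M_i=\Gamma_i\backslash G_i$
and let $\tphi_i$ be its time-change by $\alpha_i$. We assume throughout that
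\emph{the action of $\SL_2(\R)$ on $M_1$ has a spectral gap}, that is,
$L^2_0(M_1)$ has no almost invariant vectors. This is automatic if $G_1$ has no
compact factors, and it follows from the strong spectral gap assumption
of~\cite{AFR}; see~\cite[pp.~284--285]{KS} and~\cite{CHH}.

\begin{bigtheorem}\label{thm:A}
  Assume that $\phi_2$ has no splitting homogeneous factor, or that $\alpha_1$
  has polynomial deviations. If the time-change $\tphi_1$ is not trivial, then
  it is disjoint from $\phi_2$.

  If it is trivial, with transfer function $f$, then the ergodic joinings of
  $\tphi_1$ and $\phi_2$ are exactly the images of the measures
  $\alpha_1\nu^\circ$ under $(x,y)\mapsto(x,y\ub_2^{f(x)})$, where $\nu^\circ$
  is an ergodic, hence algebraic, joining of $\phi_1$ and $\phi_2$.
\end{bigtheorem}

For example, on a quotient of $\SL_n(\R)$ with $n\ge3$, every non-trivial
integrable time-change of a unipotent flow is disjoint from that flow. A
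non-trivial good time-change is disjoint from every unipotent flow.

In the next result both flows are time-changed.

\begin{bigtheorem}\label{thm:B}
  Assume that $\phi_2$ is not splitting, or that $\alpha_1$ and $\alpha_2$ have
  polynomial deviations. Let $\nu$ be an ergodic joining of $\tphi_1$ and
  $\tphi_2$ whose conditional measures over $M_1$ are atomic. Then there are an
  ergodic, hence algebraic, joining $\nu^\circ$ of $\phi_1$ and $\phi_2$ and a
  measurable function $f$ such that
  \[
    \xi_1(x,t)-\xi_2(y,t)=f(x\ub_1^t,y\ub_2^t)-f(x,y)
    \qquad\text{$\nu^\circ$-a.e.,}
  \]
  and $\nu$ is the image of $\alpha_1\nu^\circ$ under
  $(x,y)\mapsto(x,\tphi_2^{\,f(x,y)}(y))$.

  In particular, every measurable factor map $\psi$ from $\tphi_1$ to $\tphi_2$
  is of the form
  \[
    \psi(\Gamma_1\xb)=\Gamma_2\,\overline{\gb}\,\varpi(\xb)\,
    \ub_2^{w(\Gamma_1\xb)}\qquad\text{a.e.,}
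  \]
  where $w$ is measurable, $\overline\gb\in G_2$, and $\varpi\colon G_1\to G_2$
  is a surjective homomorphism with $\varpi(\ub_1^t)=\ub_2^t$ and
  $\varpi(\Gamma_1)\subset\overline\gb^{-1}\Gamma_2\overline\gb$. If $\psi$ is
  invertible, so is $\varpi$.
\end{bigtheorem}

The last part contains the main theorem of~\cite{AFR}, without the hypothesis on
the graph joining and without the term in the centraliser. For non-splitting
flows that part is already known~\cite{LW,NW}, although our proof does not rely
on these papers. We do not treat the non-semisimple targets of~\cite{NW}. On the
other hand, our first flow need not be homogeneous.

\begin{bigtheorem}\label{thm:C}
  Let $\SL_2(\R)$ act on a standard probability space $(X,\lambda)$, preserving
  $\lambda$ and with a spectral gap, and let $\phi_1$ be the horocycle flow of
  this action. Then Theorem~\ref{thm:A} and the first part of
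  Theorem~\ref{thm:B} hold with $X$ in place of $M_1$, apart from the
  algebraicity of $\nu^\circ$. Under the assumption of Theorem~\ref{thm:B},
  every factor map from $\tphi_1$ to $\tphi_2$ is a.e.\ of the form
  $\psi(x)=\zeta(x)\,\cb\,\ub_2^{w(x)}$, where $\zeta\colon X\to M_2$ is
  $\SL_2(\R)$-equivariant, $w$ is measurable, and $\cb$ is a constant element of
  the centraliser of $U_2$.
\end{bigtheorem}

This applies, for instance, to the Masur--Veech measure on a component of a
stratum of translation surfaces~\cite{AGY}.

Every ergodic flow has an integrable time-change which factors onto any
prescribed loosely Kronecker flow~\cite{Kat,ORW}. Hence the assumption in
Theorem~\ref{thm:A} cannot be omitted, and neither can the atomicity in
Theorem~\ref{thm:B}. We do not know whether atomicity holds for all non-product
ergodic joinings of two \emph{smooth} non-trivial time-changes. That case is not
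settled here.

\subsection*{Outline of the paper.}
In \S\ref{sec:prelim} we introduce \emph{correspondences}, which are
multi-valued orbit maps, and state the rigidity theorem for them from which the
three results follow. In \S\ref{sec:geometry} we estimate the relative position
of two orbits that are close at several times, and \S\ref{sec:basic} contains a
version of Ratner's Basic Lemma. We use it in \S\ref{sec:renorm} to show that
the renormalisations of a correspondence converge. The main results are deduced
in \S\ref{sec:proofs}. Appendix~\ref{sec:appendix} proves two facts about
stabilisers.

Several ideas come from earlier work. The Basic Lemma and the renormalisation
are due to Ratner~\cite{Ra86} and were developed in~\cite{Ta22,AFR}. That
regularity can be replaced by a measure estimate when $\fs$ is not an ideal goes
back to~\cite{Ra79,KVW,LW}. Lindenstrauss and Wei~\cite{LW} first used the
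spectral gap of $\SL_2(\R)$ to make the renormalisations converge, by way of a
pointwise ergodic theorem. The description of the fibres of a joining in
\S\ref{sec:fibres} follows~\cite{Ra83,Wi,Ta23}. Two steps are different here,
and they are what lets us pass from maps to joinings. Our Basic Lemma applies to
orbits which are close for an arbitrarily small proportion of the time, as two
branches of a joining may be. And we obtain convergence by showing that the set
where two renormalisations are close is almost invariant, which needs no choice
of branch.

\section{Preliminaries}\label{sec:prelim}

\subsection{Notation.}
From now on $G,\Gamma,M,\mu,U$ refer to the second flow. In $\SL_2(\R)$ let
\[
  \ub^t=\begin{pmatrix}1&t\\0&1\end{pmatrix},\qquad
  \ubar^t=\begin{pmatrix}1&0\\t&1\end{pmatrix},\qquad
  \ab^t=\begin{pmatrix}e^{t/2}&0\\0&e^{-t/2}\end{pmatrix}.
\]
A triple $\fs=\langle U,A,\overline U\rangle$ defines a homomorphism of
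$\SL_2(\R)$ onto a subgroup $S<G$. We use the same letter for a matrix and for
its image, and $|\ssb|$ is the largest modulus of an entry of the matrix $\ssb$.
Let $\cC$ and $\cZ$ be the centralisers of $U$ and of $S$ in $G$. Then
\[
  \fg=\fs\oplus\operatorname{Lie}(\cZ)\oplus\fm,
\]
where $\fm$ is a sum of non-trivial irreducible $\fs$-modules. The flow is
splitting if and only if $\fm=0$. Fix $d\ge2$ with $(\ad U)^{d+1}=0$. For
$L>0$, $\gb\in G$ and $Y\in\fg$, put
\[
  \gb^{(L)}=\ab^{-\log L}\gb\,\ab^{\log L},\qquad Y^{(L)}=\Ad(\ab^{-\log L})Y.
\]
Thus $(\ub^t)^{(L)}=\ub^{t/L}$ and $(\ubar^t)^{(L)}=\ubar^{tL}$.

The space $\fn=\ker\ad U\cap\im\ad U=\R U\oplus(\fm\cap\ker\ad U)$ is spanned by
eigenvectors of $\ad A$ with eigenvalues at least $1/2$. We use two facts of
Kostant~\cite[\S\S3.4, 3.7, 9.2]{CM}. First, the neutral elements of the triples
containing $U$ form the affine space $A+\fn$, and each of them determines its
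triple. Second, $\cC=\exp(\fn)\rtimes\cZ$. Hence, for $\gb\in\cC$, the elements
$\gb^{(L)}$ converge as $L\to\infty$, uniformly on compact sets, to the
$\cZ$-component $\gb^0$ of $\gb$. The coordinate along $U$ in $\fn$ gives a
continuous function
\begin{equation}\label{eq:ell}
  \ell\colon\cC\to\R,\qquad \ell(\gb\ub^t)=\ell(\gb)+t.
\end{equation}

Fix a compact subgroup $K<\cZ$ and an $\Ad K$-invariant Euclidean norm on $\fg$.
Let $\dist$ be the associated left-invariant distance and $B_\delta$ the open
$\delta$-ball at the identity $\eb$, so that
$KB_\delta=B_\delta K=\{\gb:\dist(\gb,K)<\delta\}$. Put
$\|\gb\|=\max(\|\Ad\gb\|,\|\Ad\gb^{-1}\|)$. Constants implied by $\ll$ depend
only on $G,\Gamma,S,K$ and this norm.

The space $(X,\lambda)$ is as in Theorem~\ref{thm:C}, with $\SL_2(\R)$ acting on
the right. Its horocycle flow is ergodic by Mautner's lemma. There are a compact
set $Q\subset\SL_2(\R)$ of positive Haar measure and a constant $C_X\geq1$ such
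that every measurable $\cE\subset X$ satisfies
\begin{equation}\label{eq:gap}
  \lambda(\cE)(1-\lambda(\cE))\le
  \frac{C_X}{|Q|}\int_Q\lambda(\cE\ssb\setminus\cE)\dd\ssb.
\end{equation}
Indeed, the spectral gap bounds the left side by a multiple of
$\sup_{\ssb\in Q_0}\lambda(\cE\ssb\triangle\cE)$, for some compact neighbourhood
$Q_0$ of the identity. Now average
$\lambda(\cE\ssb\triangle\cE)\le\lambda(\cE\ssb\ssb'\triangle\cE)
+\lambda(\cE\ssb'\triangle\cE)$ over $\ssb'\in Q_0$, and take $Q=Q_0^2$.

\subsection{Stabilisers.}
The stabiliser of $y=\Gamma\yb$ in $G$ is $\yb^{-1}\Gamma\yb$. Let
\[
  H=S\cZ\ \text{ if }\fm\neq0,\qquad H=\cZ\ \text{ if }\fm=0.
\]
For $R\ge1\ge\rho>0$, let $\cB(R,\rho)$ be the set of $y\in M$ which are fixed
by some element other than $\eb$ of $B_\rho\cdot\{\hb\in H:\|\hb\|\le R\}$. This
set is $K$-invariant. The following facts are proved in
Appendix~\ref{sec:appendix}.

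\begin{lemma}\label{lem:free}
  For $\mu$-a.e.\ $y$, the stabiliser of $y$ in $\cC$ is trivial.
\end{lemma}

\begin{proposition}\label{prop:stab}
  There are $\kappa,\kappa_1>0$ such that
  $\mu(\cB(R,\rho))\ll R^{\kappa_1}\rho^{\kappa}$.
\end{proposition}

\subsection{Correspondences.}
Fix $k\ge1$. Let $\cY$ be the space of unordered $k$-tuples of $K$-orbits in
$M$. The distance $D$ between two tuples is the minimum, over all pairings, of
the largest distance in $M/K$ between paired orbits. Then $\cY$ is complete and
separable, and each element of $S$ acts on it by a Lipschitz map. We identify a
tuple with the union of its orbits.

Given a Borel map $\Psi\colon X\to\cY$ whose values consist of $k$ distinct
orbits, let $\Omega=\{(x,y):y\in\Psi(x)\}$. Let $\nu_\Psi$ be the measure on
$\Omega$ which projects to $\lambda$ and gives each orbit in $\Psi(x)$ its
$K$-invariant measure of mass $1/k$.

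\begin{definition}\label{def:corr}
  A \emph{correspondence} is such a map $\Psi$, defined on a $\ub^t$-invariant
  conull set, together with a Borel function $z\colon\Omega\times\R\to\R$,
  continuous in $t$ and $K$-invariant in $y$, such that:
  \begin{enumerate}
  \item $\Phi^t(x,y)=(x\ub^t,y\ub^{z(x,y,t)})$ is a flow on $\Omega$, and $z$ is
    a cocycle over it;
  \item the projection of $\nu_\Psi$ to $M$ is absolutely continuous with
    respect to $\mu$;
  \item for a.e.\ $\omega\in\Omega$ we have $z(\omega,t)=t+o(t)$ as
    $t\to+\infty$. If $\fm=0$, we require $z(\omega,t)=t+O_\omega(t^{1-\eta'})$
    for some fixed $\eta'\in(0,1)$.
  \end{enumerate}
\end{definition}

\begin{theorem}\label{thm:corr}
  For every correspondence there are an $\SL_2(\R)$-equivariant map
  $\zeta\colon X\to\cY$ and a measurable function $w\colon\Omega\to\R$ such that,
  almost everywhere and for all $t$,
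  \[
    \Psi(x)\subset\zeta(x)\,\cC,\qquad
    z(\omega,t)=t+w(\Phi^t\omega)-w(\omega).
  \]
\end{theorem}

To treat the two cases together, put $\vartheta(t)=t/10$ if $\fm\ne0$, and
$\vartheta(t)=t^{1-\eta}$ with $\eta=\eta'/2$ if $\fm=0$. In both cases
$\vartheta(t)/t$ is non-increasing, and almost everywhere
\[
  N(\omega):=\sup_{t\ge0}\big(|z(\omega,t)-t|-\vartheta(t)\big)<\infty.
\]

\section{The geometry of nearby orbits}\label{sec:geometry}

\subsection{Local coordinates.}
If $\delta\le\delta_0$ with $\delta_0$ small, every $\gb\in B_\delta K$ can be
written as
\begin{equation}\label{eq:coords}
  \gb=\exp(Y)\,\cb\,\ssb,\qquad Y\in\fm,\quad \cb\in\cZ,\quad\ssb\in\SL_2(\R),
\end{equation}
with $|Y|$, $\dist(\cb,K)$ and $|\ssb-1|$ all $\ll\delta$. We take $\delta_0$ so
small that these three quantities are at most $1/2$.

The group $S\cZ$ lies in the normaliser of $\fs$, a closed subgroup whose Lie
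algebra is complementary to $\fm$. Therefore
\begin{equation}\label{eq:unique}
  \exp(Y)S\cZ=\exp(Y')S\cZ,\quad Y,Y'\in\fm\text{ small enough}
  \quad\Longrightarrow\quad Y=Y'.
\end{equation}

\subsection{Interpolation.}
We shall use Lagrange interpolation in the following form. Suppose that a
polynomial of degree at most $n\le d$ is bounded by $1$ at $n+1$ points of
$[-2L,2L]$ with mutual distances at least $\theta L$. Then its coefficient of
degree $j$ is $\ll\theta^{-n}L^{-j}$.

\begin{lemma}\label{lem:interp}
  Let $\gb\in B_{\delta_0}K$ be as in~\eqref{eq:coords}, and let $L,E\ge1$ and
  $0<\theta<1$. Suppose that $\Delta_0,\dots,\Delta_d\in[-2L,2L]$ have mutual
  distances at least $\theta L$, that $|\Delta_i'-\Delta_i|\le2E$, and that
  \[
    |\Ad(\ub^{-\Delta_i})Y|\le1,\qquad
    |\ub^{-\Delta_i}\ssb\,\ub^{\Delta_i'}|\le2\qquad(0\le i\le d).
  \]
  Then
  \[
    |Y^{(L)}|\ll\theta^{-d}L^{-1/2},\qquad
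    |\ssb^{(L)}-1|\ll\theta^{-2}\frac EL,\qquad
    |\Ad(\gb)U-U|\ll\theta^{-d}\frac EL.
  \]
\end{lemma}

\begin{proof}
  Let $\pi$ be the projection of $\fm$ onto $\fm\cap\ker\ad U$ along
  $\fm\cap\im\ad\overline U$. It commutes with $\ad A$, and its image lies in
  $\fn$. Hence the polynomial
  \[
    P(t)=\pi\Ad(\ub^{-t})Y^{(L)}=\big(\pi\Ad(\ub^{-tL})Y\big)^{(L)}
  \]
  is $\ll L^{-1/2}$ at the points $\Delta_i/L$, and its coefficients are
  $\ll\theta^{-d}L^{-1/2}$. The linear map $Y^{(L)}\mapsto P$ is injective,
  because the last non-zero vector $(\ad U)^jY^{(L)}$ is fixed by $\pi$. This
  gives the first bound. Interpolating $t\mapsto\Ad(\ub^{-t})Y$ also gives
  $|[U,Y]|\ll\theta^{-d}/L$.

  Write $\ssb=(s_{ij})$. The first row of $\ub^{-\Delta}\ssb\,\ub^{\Delta'}$ is
  \[
    \big(s_{11}-\Delta s_{21},\ \
    (s_{11}-\Delta s_{21})\Delta'+s_{12}-\Delta s_{22}\big).
  \]
  So $|(s_{11}-s_{22})\Delta_i-s_{21}\Delta_i^2|\ll E$ for all $i$, and
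  interpolation gives $|s_{11}-s_{22}|+L|s_{21}|\ll\theta^{-2}E/L$. Since
  $s_{11}\ge1/2$ and $s_{11}^2-1=s_{11}(s_{11}-s_{22})+s_{12}s_{21}$, the same
  bound holds for $|s_{11}-1|$. The off-diagonal entries of $\ssb^{(L)}$ are
  $s_{12}/L$ and $Ls_{21}$, so the second bound follows. The third follows from
  $|\Ad(\ssb)U-U|\ll|s_{11}-1|+|s_{21}|$, from $\Ad(\cb)U=U$, and from the bound
  on $[U,Y]$.
\end{proof}

\section{The Basic Lemma}\label{sec:basic}

\subsection{Statement.}

\begin{lemma}[Basic Lemma]\label{lem:basic}
  Given $\eps\in(0,1)$ and $N\ge0$, there are positive constants
  $\delta,T_0,C_0$ and a $K$-invariant set $M_\eps\subset M$, with
  $\mu(M_\eps)\ge1-\eps$, for which the following holds. Let $T\ge T_0$, let
  $J\subset[0,T]$ be measurable, and let $y,y'\in M$ and
  $\sigma,\sigma'\colon J\to\R$. Assume that:
  \begin{enumerate}
  \item for $t\in J$ we have $y\ub^{\sigma(t)}\in M_\eps$ and
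    $y'\ub^{\sigma'(t)}=y\ub^{\sigma(t)}\gb_t$, where
    $\gb_t=\exp(Y_t)\cb_t\ssb_t\in B_\delta K$;
  \item for $t<t'$ in $J$, both $\sigma(t')-\sigma(t)$ and
    $\sigma'(t')-\sigma'(t)$ differ from $t'-t$ by at most
    $N+4\vartheta(t'-t)$.
  \end{enumerate}
  Put $E=1+\sup_J|\sigma-\sigma'|$. Then, for all $t\in J$ outside a set of
  measure at most $\eps T$,
  \[
    |\Ad(\gb_t)U-U|\le C_0\frac ET,\qquad
    \dist(\gb_t^{(T)},\cb_t)\le C_0\Big(T^{-1/2}+\frac ET\Big).
  \]
\end{lemma}

Clearly $\delta$ may be decreased. The proof is an induction on dyadic scales.
Orbits which stay close for time $L$ cannot change their relative lift to $G$
within time $2L$. Interpolation then recovers closeness for time $2L$, provided
that $J$ is not polynomially sparse at that scale. We discard the times where it
is, and the total loss is small.

\subsection{Choice of constants.}
Let $\eta_0=1/8$ if $\fm\ne0$, and $\eta_0=\eta/3$ if $\fm=0$. Fix $b>0$ with
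\[
  7bd\le\tfrac18,\qquad 7bd\,\kappa_1\le\tfrac12\kappa\eta_0,
  \qquad\text{and }b<\eta/4\text{ if }\fm=0.
\]
Let $L_j=2^jL_0$, where $L_0$ is large in terms of $\eps$ and $N$, and put
\[
  M_\eps=\big\{y: y\ab^{\log L_j}\notin\cB(L_j^{7bd},L_j^{-\eta_0})
  \text{ for all }j\ge0\big\}.
\]
By Proposition~\ref{prop:stab}, the complement has measure
$\ll\sum_jL_j^{-\kappa\eta_0/2}$. Hence $\mu(M_\eps)\ge1-\eps$ for $L_0$ large.

We call $t\in J$ \emph{$L$-good} if
\[
  \begin{cases}
    |Y_t^{(L)}|\le L^{-1/4}\ \text{ and }\ |\ssb_t^{(L)}|\le L^{3b},
    &\text{when }\fm\ne0,\\
    |\ssb_t^{(L)}-1|\le L^{-\eta/2},&\text{when }\fm=0.
  \end{cases}
\]
We choose $\delta\le\delta_0$ so small that every $t\in J$ is $L_0$-good.

\subsection{Lifts do not change.}

\begin{lemma}\label{lem:coherent}
  Let $L=L_j$, and let $t,t'\in J$ be $L$-good with $|t-t'|\le2L$. Put
  $\Delta=\sigma(t')-\sigma(t)$ and $\Delta'=\sigma'(t')-\sigma'(t)$. Then
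  \[
    Y_{t'}=\Ad(\ub^{-\Delta})Y_t,\qquad
    \ssb_{t'}=\pm\,\ub^{-\Delta}\ssb_t\,\ub^{\Delta'}.
  \]
\end{lemma}

\begin{proof}
  By assumption~2, $|\Delta|,|\Delta'|\le4L$. By assumption~1, the element
  $\nb=\gb_t\ub^{\Delta'}\gb_{t'}^{-1}\ub^{-\Delta}$ fixes $y\ub^{\sigma(t)}$.
  So $\nb^{(L)}$ fixes $y\ub^{\sigma(t)}\ab^{\log L}$. We have
  \[
    \nb^{(L)}=\exp(Y_t^{(L)})\exp\big(-\Ad(\hb)Y_{t'}^{(L)}\big)\,
    \hb\,\ub^{-\Delta/L},\qquad
    \hb=\cb_t\cb_{t'}^{-1}\,\ssb_t^{(L)}\ub^{\Delta'/L}(\ssb_{t'}^{(L)})^{-1}.
  \]
  If $\fm\ne0$, then $\|\hb\|\ll L^{6bd}$, and both exponentials are within
  $O(L^{6bd-1/4})$ of $\eb$. If $\fm=0$, there are no exponentials and
  $|\Delta-\Delta'|\ll L^{1-\eta}$. Then $\nb^{(L)}$ is the product of an element
  within $O(L^{-\eta/2})$ of $\eb$ and of $\cb_t\cb_{t'}^{-1}\in\cZ$. In both
  cases, for $L_0$ large,
  \[
    \nb^{(L)}\in B_{L^{-\eta_0}}\cdot\{\hb'\in H:\|\hb'\|\le L^{7bd}\}.
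  \]
  As $y\ub^{\sigma(t)}\in M_\eps$, this forces $\nb=\eb$, that is,
  $\gb_{t'}=\ub^{-\Delta}\gb_t\ub^{\Delta'}$.

  Conjugate this identity by $\ab^{\log L}$. The vectors $Y_{t'}^{(L)}$ and
  $\Ad(\ub^{-\Delta/L})Y_t^{(L)}$ are $\ll L^{-1/4}$, so they are equal
  by~\eqref{eq:unique}. It remains that
  $\cb_{t'}\ssb_{t'}=\cb_t\ub^{-\Delta}\ssb_t\ub^{\Delta'}$ in $G$. Since
  $S\cap\cZ$ is central in $S$, the second identity follows.
\end{proof}

\subsection{Proof of the Basic Lemma.}
Take $T_0>2L_0$, and let $j_*$ be the least index with $2L_{j_*}\ge T$. Put
$J_0=J$. For $1\le j\le j_*$, cut $[0,T]$ into at most $2T/L_j$ intervals of
length at most $L_j$. Obtain $J_j$ from $J_{j-1}$ by deleting each of these
intervals in which $J_{j-1}$ has measure less than $L_j^{1-b}$. For $L_0$ large,
\[
  |J\setminus J_{j_*}|\le2T\sum_{j\ge1}L_j^{-b}\le\eps T/2.
\]

We claim that every $t\in J_j$ is $L_j$-good. Assume this for $j-1$, put
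$L=L_j$, and let $t\in J_j$. The interval containing $t$ contains points
$t_0,\dots,t_d\in J_{j-1}$ with mutual distances at least $L^{1-b}/(d+1)$. Put
$\Delta_i=\sigma(t_i)-\sigma(t)$ and $\Delta'_i=\sigma'(t_i)-\sigma'(t)$. By
assumption~2, and since $L_0$ is large, the $\Delta_i$ lie in $[-2L,2L]$ and have
mutual distances at least $L^{1-b}/(2d+2)$. Moreover
$|\Delta_i-\Delta_i'|\ll\vartheta(L)$. Lemma~\ref{lem:coherent}, at scale
$L_{j-1}$, applies to each pair $t,t_i$. It shows that $\gb_t$ satisfies the
remaining assumptions of Lemma~\ref{lem:interp}. Thus
\[
  |Y_t^{(L)}|\ll L^{bd-1/2},\qquad
  |\ssb_t^{(L)}-1|\ll L^{2b}\vartheta(L)/L.
\]
By the choice of $b$, and for $L_0$ large, $t$ is $L$-good. The claim follows.

If $|J_{j_*}|\le\eps T/2$, then $|J|\le\eps T$ and there is nothing to prove.
Otherwise $J_{j_*}$ contains $d+1$ points with mutual distances at least
$\eps T/(2d+2)$. Lemma~\ref{lem:coherent} applies to all pairs in $J_{j_*}$. For
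$T_0$ large we may therefore apply Lemma~\ref{lem:interp} to any $\gb_t$ with
$t\in J_{j_*}$, taking $L=T$, $\theta=\eps/(4d+4)$ and $E$ as in the statement.
Since $\dist(\gb_t^{(T)},\cb_t)\ll|Y_t^{(T)}|+|\ssb_t^{(T)}-1|$, both estimates
follow.\qed

\section{Renormalisation}\label{sec:renorm}

In this section we prove Theorem~\ref{thm:corr}. For $\tau\ge0$ define
\[
  \Psi_\tau(x)=\Psi(x\ab^{-\tau})\ab^\tau,\qquad
  z_\tau(x\ab^\tau,y\ab^\tau,t)=e^{-\tau}z(x,y,e^\tau t).
\]
This is again a correspondence, and its function $N_\tau$ satisfies
$N_\tau(x\ab^\tau,y\ab^\tau)\le N(x,y)$. The projections to $M$ of the measures
$\nu_{\Psi_\tau}$ are translates of one measure, so they are absolutely
continuous uniformly in $\tau$.

\subsection{The good sets.}\label{sec:good}
Let $0<\eps<1/(2k^2)$. Choose $N_0$ so that $N(x,y)\le N_0$ for all
$y\in\Psi(x)$, outside a set of $x$ of measure $\eps$. Apply the Basic Lemma
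with the parameters $\eps'\le\eps$ and $2N_0$, and put
\[
  \cG_\tau=\{x: y\in M_{\eps'}\text{ and }N_\tau(x,y)\le N_0
  \text{ for all }y\in\Psi_\tau(x)\}.
\]
By uniform absolute continuity we can choose $\eps'$ so that
$\lambda(\cG_\tau)\ge1-2\eps$ for all $\tau\ge0$. By the cocycle identity, if
$y\in\Psi_\tau(x)$, the function $t\mapsto z_\tau(x,y,t)$ satisfies assumption~2
of the Basic Lemma on the set of times with $x\ub^t\in\cG_\tau$.

\subsection{Nearby branches differ by the centraliser.}

\begin{proposition}\label{prop:exact}
  For every $\eps>0$ there is $\delta>0$ with the following property. Let
  $\tau\ge0$. Let $\Psi'$ be either $\Psi_{\tau'}$ with $\tau'\ge0$, or a Borel
  map $X\to\cY$ with $\Psi'(x\ub^t)=\Psi'(x)\ub^t$. Then, outside a set of $x$
  of measure at most $\eps$, every $\gb\in B_\delta K$ with
  $\Psi_\tau(x)\gb\cap\Psi'(x)\ne\varnothing$ belongs to $\cC$.
\end{proposition}

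\begin{proof}
  Use the constants of \S\ref{sec:good}. In the second case put $z_{\tau'}=t$
  and $\cG_{\tau'}=X$. For $\beta>0$, let $W_\beta$ be the set of
  $x\in\cG_\tau\cap\cG_{\tau'}$ which admit an element $\gb$ as in the statement
  with $|\Ad(\gb)U-U|\ge\beta$. These conditions on $\gb$ are unchanged by
  multiplication by $K$ on either side.

  Fix a typical $x$, and representatives $y_i$ and $y_j'$ of the orbits in
  $\Psi_\tau(x)$ and $\Psi'(x)$. Put $\sigma_i(t)=z_\tau(x,y_i,t)$ and
  $\sigma'_j(t)=z_{\tau'}(x,y'_j,t)$. The set of $t\in[0,T]$ with
  $x\ub^t\in W_\beta$ is the union of $k^2$ sets $J_{ij}$, on which
  \[
    y_j'\ub^{\sigma_j'(t)}=y_i\ub^{\sigma_i(t)}\gb_t,\qquad
    \gb_t\in B_\delta K,\qquad |\Ad(\gb_t)U-U|\ge\beta.
  \]
  The Basic Lemma applies to each $J_{ij}$, with $E=o(T)$. For large $T$ its
  first estimate fails at every point of $J_{ij}$, so $|J_{ij}|\le\eps T$. By
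  the ergodic theorem, $\lambda(W_\beta)\le k^2\eps$. Letting $\beta\to0$ proves
  the claim with $(k^2+4)\eps$ in place of $\eps$.
\end{proof}

\subsection{Asymptotic equivariance.}

\begin{proposition}\label{prop:equiv}
  For every $\ssb\in\SL_2(\R)$, we have
  $D(\Psi_\tau(x\ssb),\Psi_\tau(x)\ssb)\to0$ in measure as $\tau\to\infty$. In
  particular, for every $h\in\R$,
  \begin{equation}\label{eq:slow}
    D(\Psi_{\tau+h},\Psi_\tau)\to0\quad\text{in measure as }\tau\to\infty.
  \end{equation}
\end{proposition}

\begin{proof}
  The case $\ssb=\ab^{-h}$ gives~\eqref{eq:slow}, because
  $\Psi_{\tau+h}(x)=\Psi_\tau(x\ab^{-h})\ab^h$. The elements $\ssb$ with the
  stated property form a subgroup, since they preserve $\lambda$ and act on
  $\cY$ by Lipschitz maps. This subgroup contains $\ub^t$ for $t>0$, since
  $z_\tau(\cdot,t)\to t$ in measure. It is therefore enough to treat
  $\ssb=\ubar^1$.

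  Take $\eps$, $N_0$ and $\delta$ as in \S\ref{sec:good}, with $\delta\le\eps$.
  Let $\eps_1>0$ be small in terms of these, and put
  \[
    r=e^{-\tau},\qquad T=\eps_1e^\tau,\qquad x'=x\ubar^r.
  \]
  Below, $o(1)$ refers to $\tau\to\infty$ with the other constants fixed. A
  matrix computation gives
  \begin{equation}\label{eq:mobius}
    \ubar^r\ub^{q(t)}=\ub^t\,\lb(t),\qquad q(t)=\frac t{1-rt},\qquad
    \lb(t)=\begin{pmatrix}1-rt&0\\r&(1-rt)^{-1}\end{pmatrix}.
  \end{equation}
  Thus $x'\ub^{q(t)}=x\ub^t\lb(t)$, and $|\lb(t)-1|\ll\eps_1$ for $|t|\ll T$ and
  $\tau$ large. Let
  \[
    J=\big\{t\in[0,T]: x\ub^t\in\cG_0,\ x'\ub^{q(t)}\in\cG_0,\
    D\big(\Psi(x\ub^t),\Psi(x'\ub^{q(t)})\big)<\delta/2\big\}.
  \]
  As for any measurable map, $D(\Psi(x\ssb),\Psi(x))\to0$ in measure when
  $\ssb\to1$. So, if $\eps_1$ is small, each $t\in[0,T]$ lies outside $J$ with
  probability at most $5\eps$. Outside a set of $x$ of measure $12\eps$ we thus
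  have $|J|\ge T/2$ and $x'\in\cG_0$. Fix such an $x$.

  Let $y_i$ and $y_j'$ represent the orbits in $\Psi(x)$ and $\Psi(x')$, and put
  \[
    \sigma_i(t)=z(x,y_i,t),\qquad z_j(t)=z(x',y_j',q(t)),\qquad
    \sigma_j'=q^{-1}(z_j)=\frac{z_j}{1+rz_j}.
  \]
  With $y_j''=y_j'\ubar^{-r}$, formula~\eqref{eq:mobius} gives
  \begin{equation}\label{eq:undo}
    y_j'\ub^{z_j(t)}=y_j''\ub^{\sigma_j'(t)}\,\lb(\sigma_j'(t)).
  \end{equation}

  We check assumption~2 of the Basic Lemma for $\sigma_j'$. Since $x'\in\cG_0$,
  we have $|z_j-q|\le N_0+2\vartheta(T)$ on $[0,T]$. For $t<t'=t+\Delta$ in $J$,
  \[
    z_j(t')-z_j(t)=\Delta\,(1+rq(t))(1+rq(t'))+e,\qquad
    |e|\le N_0+2\vartheta(\Delta),
  \]
  because the first term on the right equals $q(t')-q(t)\le2\Delta$. Dividing by
  $(1+rz_j(t))(1+rz_j(t'))$, we get
  \[
    \sigma_j'(t')-\sigma_j'(t)=\Delta+O\big(r\Delta(N_0+\vartheta(T))\big)
    +(1+O(\eps_1))\,e.
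  \]
  Here $r\Delta\le\eps_1$ and $r\Delta\vartheta(T)\le\eps_1\vartheta(\Delta)$.
  So the total error is at most $2N_0+4\vartheta(\Delta)$, as required. By
  condition~3 of Definition~\ref{def:corr}, after discarding a set of $x$ of
  measure $o(1)$ we also have $|\sigma_i(t)-t|+|\sigma_j'(t)-t|\le o(1)T$ on
  $[0,T]$.

  Apply the Basic Lemma to each pair $y_i,y_j''$, on the set
  \[
    J_{ij}=\{t\in J: y_j''\ub^{\sigma_j'(t)}\in y_i\ub^{\sigma_i(t)}B_\delta K\}.
  \]
  The exceptional sets have total measure at most $k^2\eps T<T/2$. Pick $t\in J$
  outside all of them. By~\eqref{eq:undo} and the definition of $J$, there is a
  permutation $i\mapsto j$ such that $t\in J_{ij}$ for every $i$, provided that
  $\eps_1$ is small. For each such pair,
  $y_j''\ub^{\sigma_j'(t)}=y_i\ub^{\sigma_i(t)}\gb_t$, where $\gb_t^{(T)}$ is
  within $o(1)$ of $\cb_t$. As $e^\tau/T$ is fixed, the same holds for
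  $\gb_t^{(e^\tau)}$. Multiplying by $\ab^\tau$, we find
  \[
    y_j'\ab^\tau\ubar^{-1}
    =y_i\ab^\tau\,\ub^{r\sigma_i(t)}\gb_t^{(e^\tau)}\ub^{-r\sigma_j'(t)}
    \in y_i\ab^\tau\cb_t B_{o(1)}.
  \]
  Now $\dist(\cb_t,K)\ll\eps$, while $\Psi(x)\ab^\tau=\Psi_\tau(x\ab^\tau)$ and
  $\Psi(x')\ab^\tau=\Psi_\tau(x\ab^\tau\ubar^1)$. Therefore
  \[
    D\big(\Psi_\tau(x\ubar^1)\ubar^{-1},\Psi_\tau(x)\big)\ll\eps+o(1)
  \]
  outside a set of measure $12\eps+o(1)$. As $\eps$ is arbitrary, we are done.
\end{proof}

\subsection{No intermediate distances.}
The next two lemmas say that, for large $\tau$, close branches are extremely
close.

\begin{lemma}\label{lem:sep}
  For every $\eps>0$ there is $\delta_1>0$ such that, for all $\beta>0$,
  \[
    \limsup_{\tau\to\infty}\lambda\big\{x:
    \Psi_\tau(x)\gb\cap\Psi_\tau(x)\ne\varnothing\text{ for some $\gb$ with }
    \beta\le\dist(\gb,K)<\delta_1\big\}\le\eps.
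  \]
\end{lemma}

\begin{proof}
  Let $F(x)=\{\gb\in\cC:\Psi(x)\gb\cap\Psi(x)\neq\varnothing\}$. By
  Lemma~\ref{lem:free}, for a.e.\ $x$ this is a union of at most $k^2$ double
  cosets $K\gb K$. So $F(x)$ is compact, and $\dist(\gb^0,K)$ takes finitely many
  values on it. Choose $\delta_1$ so that, outside a set of measure $\eps/2$,
  none of these values lies in $(0,2\delta_1)$. Require also that
  Proposition~\ref{prop:exact} holds with $\eps/2$ and $\delta_1$.

  Outside a set of measure $\eps/2$, an element $\gb$ as in the statement then
  lies in $\cC$. Hence $\gb=\hb^{(e^\tau)}$ with $\hb\in F(x\ab^{-\tau})$.
  Finally, $\sup_{\hb\in F(x)}\dist(\hb^{(e^\tau)},\hb^0)\to0$ for a.e.\ $x$,
  and thus in measure. So, outside a further set of measure $\eps/2+o(1)$, the
  number $\dist(\gb,K)$ is less than $\beta$ or greater than $\delta_1$.
\end{proof}

For integers $n,n'\ge0$, put
$\cE_{n,n'}(\delta)=\{x:D(\Psi_n(x),\Psi_{n'}(x))<\delta\}$.

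\begin{lemma}\label{lem:nogap}
  For every $\eps>0$, all sufficiently small $\delta>0$, and all
  $\delta'\in(0,\delta)$,
  \[
    \limsup_{n,n'\to\infty}
    \lambda\big(\cE_{n,n'}(\delta)\setminus\cE_{n,n'}(\delta')\big)\le2\eps.
  \]
\end{lemma}

\begin{proof}
  Take $\delta_1$ from Lemma~\ref{lem:sep}. Let $\delta$ be as in
  Proposition~\ref{prop:exact}, and so small that $\dist(\gb^0,K)<\delta_1/2$
  for all $\gb\in\cC\cap B_\delta K$. We shall use the identity
  $\Psi_{n+\tau}(x\ab^\tau)=\Psi_n(x)\ab^\tau$.

  First fix $n,n'$ and $\beta>0$. Let $W_\beta$ be the set of $x$ for which
  there are $y\in\Psi_n(x)$ and $\gb\in\cC\cap B_\delta K$ with
  $y\gb\in\Psi_{n'}(x)$ and $\dist(\gb^0,K)\ge\beta$. For such $x$,
  \[
    y\ab^\tau\in\Psi_{n+\tau}(x\ab^\tau),\qquad
    y\ab^\tau\gb^{(e^\tau)}\in\Psi_{n'+\tau}(x\ab^\tau).
  \]
  Let $\tau\to\infty$. By~\eqref{eq:slow}, outside a set of measure $o(1)$ the
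  second point is within $o(1)$ of $\Psi_{n+\tau}(x\ab^\tau)$. That set then
  contains two points which differ by an element within $o(1)$ of $\gb^0$.
  Lemma~\ref{lem:sep} gives $\lambda(W_\beta)\le\eps$, for every $\beta>0$.

  Together with Proposition~\ref{prop:exact}, this shows the following. For all
  $x\in\cE_{n,n'}(\delta)$ outside a set of measure $2\eps$, the orbits of
  $\Psi_n(x)$ and $\Psi_{n'}(x)$ are paired by elements
  $\gb\in\cC\cap B_\delta K$ with $\gb^0\in K$. Choose $h>0$, independent of
  $n,n'$, such that $\dist(\gb^{(e^h)},K)<\delta'/2$ for all such $\gb$. Then
  \[
    \lambda\{D(\Psi_{n+h},\Psi_{n'+h})<\delta'/2\}
    \ge\lambda(\cE_{n,n'}(\delta))-2\eps.
  \]
  By~\eqref{eq:slow}, the left side is at most
  $\lambda(\cE_{n,n'}(\delta'))+o(1)$ as $n,n'\to\infty$.
\end{proof}

\subsection{Convergence.}

\begin{proposition}\label{prop:conv}
  The sequence $(\Psi_n)$ converges in measure.
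\end{proposition}

\begin{proof}
  Let $\eps<1/(100C_X)$, let $\delta$ be as in Lemma~\ref{lem:nogap}, and write
  $\cE_{n,n'}=\cE_{n,n'}(\delta)$. Fix $\ssb\in\SL_2(\R)$. If $\delta'$ is small
  in terms of $\ssb$, Proposition~\ref{prop:equiv} gives
  $\lambda(\cE_{n,n'}(\delta')\ssb\setminus\cE_{n,n'})\to0$ as $n,n'\to\infty$.
  By Lemma~\ref{lem:nogap},
  \[
    \limsup_{n,n'\to\infty}\lambda(\cE_{n,n'}\ssb\setminus\cE_{n,n'})\le2\eps.
  \]
  Inserting this in~\eqref{eq:gap} and using Fatou's lemma, we find $n_0$ such
  that
  \begin{equation}\label{eq:dichotomy}
    \lambda(\cE_{n,n'})\le6C_X\eps\quad\text{or}\quad
    \lambda(\cE_{n,n'})\ge1-6C_X\eps\qquad(n,n'\ge n_0).
  \end{equation}
  By Lemma~\ref{lem:nogap} with $\delta'=\delta/2$ and by~\eqref{eq:slow}, we
  may enlarge $n_0$ so that also
  \[
    \lambda(\cE_{n,n'+1})\ge\lambda(\cE_{n,n'})-3\eps\qquad(n,n'\ge n_0).
  \]
  Since $\lambda(\cE_{n,n})=1$, induction on $n'$ shows that the second
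  alternative in~\eqref{eq:dichotomy} holds for all $n'\ge n\ge n_0$. As $\eps$
  and $\delta$ can be arbitrarily small, $(\Psi_n)$ is Cauchy in measure.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:corr}]
  Let $\zeta=\lim\Psi_n$. By Proposition~\ref{prop:equiv}, for each $\ssb$ we
  have $\zeta(x\ssb)=\zeta(x)\ssb$ a.e. After a change on a null set, $\zeta$ is
  equivariant on an invariant conull set~\cite[Proposition~B.5]{Zi}.
  Proposition~\ref{prop:exact}, applied to $\Psi_n$ and $\zeta$, shows that
  $\Psi_n(x)\subset\zeta(x)\cC$ with probability tending to $1$. This inclusion
  is equivalent to $\Psi(x\ab^{-n})\subset\zeta(x\ab^{-n})\cC$, because $\ab^n$
  normalises $\cC$. Hence $\Psi(x)\subset\zeta(x)\cC$ a.e.

  For $\omega=(x,y)\in\Omega$, let $F(\omega)=\{\gb\in\cC:y\in\zeta(x)\gb\}$. By
  Lemma~\ref{lem:free}, this is almost surely a non-empty union of at most $k$
  cosets $K\gb$, so it is compact. By definition,
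  \begin{equation}\label{eq:F}
    F(\Phi^t\omega)=F(\omega)\,\ub^{z(\omega,t)-t}.
  \end{equation}
  With $\ell$ as in~\eqref{eq:ell}, the function
  $w(\omega)=\max_{F(\omega)}\ell$ has the required property.
\end{proof}

\section{Proofs of the main results}\label{sec:proofs}

We argue on a general space $X$, which includes the case $X=M_1$. Let $\nu$ be an
ergodic joining of $\tphi_1$ and $\tphi_2$. The probability measure
$\alpha_1^{-1}\nu$ projects to $\lambda$, and it is invariant and ergodic under
\begin{equation}\label{eq:Phi}
  \Phi^t(x,y)=(x\ub^t,y\ub^{z(x,y,t)}),\qquad
  \text{where }\ \xi_2(y,z(x,y,t))=\xi_1(x,t).
\end{equation}
By the ergodic theorem, $z=t+o(t)$. If both $\alpha_i$ have polynomial
deviations, so does $z$. We choose the conditional measures $\nu_x$ over $X$ to
be equivariant on an invariant conull set.

We shall also use the following remark. Suppose that the second marginal of a
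measure is absolutely continuous. Move the second coordinate measurably along
its orbit, and suppose that the new marginal is a $\phi_2$-invariant probability
measure. Then it equals $\mu$, because the generic points for $\mu$ form a
conull union of orbits.

\subsection{Fibres of joinings with a homogeneous flow.}\label{sec:fibres}
Suppose that $\alpha_2=1$. Let $\Lambda$ be the closed group of those
$\cb\in\cC$ for which $(x,y)\mapsto(x,y\cb)$ preserves $\nu$.

\begin{lemma}\label{lem:fibres}
  If $\Lambda$ is compact, there is $k\ge1$ such that a.e.\ $\nu_x$ is carried by
  $k$ orbits of $\Lambda$, each of mass $1/k$.
\end{lemma}

\begin{proof}
  Fix a Polish topology on $X$ and a countable algebra generating its Borel
  sets. Call $(x,y)$ \emph{generic} if the forward averages of
  $1_F\otimes\varphi$ along its orbit converge to the $\nu$-integral, for all $F$
  in the algebra and all $\varphi\in C_c(M)$. If $(x,y)$ and $(x,y\cb)$ are
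  generic and $\cb\in\cC$, then $\cb\in\Lambda$.

  Let $\Omega_0$ be a compact set of generic points with $\nu(\Omega_0)>0.9$.
  There are $T_1$ and a set $\Omega_1$ of generic points, of positive measure,
  whose orbits spend at least $90\%$ of $[0,T]$ in $\Omega_0$ for all
  $T\ge T_1$. We claim that if $(x,y)$ and $(x,y\exp Y)$ lie in $\Omega_1$ and
  $Y\in\fg$ is small enough, then $[U,Y]=0$.

  Otherwise there are such pairs with $Y_n\to0$ and $[U,Y_n]\ne0$. Let $T_n$ be
  the first positive time $t$ at which $|\Ad(\ub^{-t})Y_n|=1$, so that
  $T_n\to\infty$. Along a subsequence, the polynomials
  $P_n(t)=\Ad(\ub^{-tT_n})Y_n$ converge to a polynomial $P$ with $P(0)=0$ and
  $|P(1)|=1$. The derivatives $P_n'=-T_n[U,P_n]$ are bounded on $[0,1]$, and
  $P_n-P_n(0)$ takes values in $\im\ad U$. Hence $P$ takes values in $\fn$.

  Choose $\beta>0$ such that $|P|\ge\beta$ on half of $[0,1]$. There are
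  $t_n\in[0,1]$ with $|P(t_n)|\ge\beta$ such that both orbits lie in $\Omega_0$
  at time $t_nT_n$. In the limit, $\Omega_0$ contains two points $(x,y)$ and
  $(x,y\exp Y)$ with $0\ne Y\in\fn$. Then $\Lambda$ contains a non-trivial
  unipotent element, contradicting its compactness.

  By the claim, nearby points in a fibre of $\Omega_1$ differ by an element of
  $\Lambda$. So each fibre of $\Omega_1$ lies in countably many
  $\Lambda$-orbits. The invariant function $(x,y)\mapsto\nu_x(y\Lambda)$ is
  therefore positive on a set of positive measure, and by ergodicity it is a
  positive constant.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:A}.}
Suppose that $\tphi_1$ and $\phi_2$ are not disjoint. Replace $\phi_2$ by a
homogeneous factor of least dimension which is not disjoint from $\tphi_1$. The
assumption of the theorem still holds. Let $\nu$ be an ergodic joining other than
the product.

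We first show that $\Lambda$ is compact. If not, its projection to some simple
factor $G'$ of $\Ad G$ is unbounded. By the Howe--Moore theorem, the
$\Lambda$-invariant functions in $L^2(M)$ are invariant under the corresponding
simple normal subgroup $G''$ of $G$. They are thus defined on
$\Gamma N\backslash G$, where $N$ is the identity component of
$\overline{\Gamma G''}=\Gamma N$. The group $N$ is normal in $G$, by Borel's
density theorem and the ergodicity of $\phi_2$. For bounded $F$ on $X$, the
conditional expectation of $F$ with respect to $\nu$, given $y$, is
$\Lambda$-invariant, so it is defined on $\Gamma N\backslash G$. By minimality,
$\nu$ projects to the product measure on $X\times(\Gamma N\backslash G)$. All
these conditional expectations are then constant, and $\nu$ is the product. This
is a contradiction.

The compact group $\Lambda$ acts affinely on $A+\fn$, so it has a fixed point.
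Using the corresponding triple, we may assume that $\Lambda<\cZ$. Put
$K=\Lambda$, and let $\Psi(x)$ consist of the $k$ orbits given by
Lemma~\ref{lem:fibres}. With $z(x,y,t)=\xi_1(x,t)$, this is a correspondence,
and $\nu_\Psi=\alpha_1^{-1}\nu$. Theorem~\ref{thm:corr} gives
\[
  \xi_1(x,t)-t=w(\Phi^t(x,y))-w(x,y).
\]
By its construction, $w$ is continuous on each $K$-orbit. So
$f(x)=\max_{y\in\Psi(x)}w(x,y)$ is finite, and it satisfies~\eqref{eq:trivial}.
Thus the time-change is trivial.

For the second statement, \eqref{eq:trivial} shows that
$(x,y)\mapsto(x,y\ub^{-f(x)})$ conjugates $\Phi$ to $\phi_1\times\phi_2$. By the
remark on marginals, it induces a bijection between the measures
$\alpha_1^{-1}\nu$ and the ergodic joinings of $\phi_1$ and $\phi_2$. When
$X=M_1$, the latter are algebraic by Ratner's theorem.\qed

\subsection{Proof of Theorems~\ref{thm:B} and~\ref{thm:C}.}
By ergodicity, $\nu_x$ is the uniform measure on a set $\Psi(x)$ of $k$ points.
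With $K=\{\eb\}$ and $z$ as in~\eqref{eq:Phi}, this is a correspondence. Let $w$
be given by Theorem~\ref{thm:corr}, and for $\omega=(x,y)$ put
\[
  y^\circ=y\ub^{-w(\omega)},\qquad\Theta(\omega)=(x,y^\circ).
\]
Then $\Theta\circ\Phi^t=(\phi_1^t\times\phi_2^t)\circ\Theta$. By the remark on
marginals, $\nu^\circ=\Theta_*(\alpha_1^{-1}\nu)$ is an ergodic joining of
$\phi_1$ and $\phi_2$.

The number of other points of $\Psi(x)$ on the forward orbit of $y$ is
$\Phi$-invariant, and it vanishes on a set of positive measure. So it vanishes
a.e., and $\Theta$ is injective on a conull set. We may therefore define
$f(\Theta\omega)=\xi_2(y^\circ,w(\omega))$, which means that
$y=\tphi_2^{\,f(\Theta\omega)}(y^\circ)$. Apply $\xi_2(y^\circ,\cdot)$ to the
identity $w(\omega)+z(\omega,t)=t+w(\Phi^t\omega)$. This yields
\[
  f(\Theta\omega)+\xi_1(x,t)=\xi_2(y^\circ,t)+f(\Theta\Phi^t\omega),
\]
which proves the first part of Theorem~\ref{thm:B}, for any $X$.

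Now let $\nu$ be the graph joining of a factor map $\psi$, so that $k=1$. The
set $F(\omega)$ in~\eqref{eq:F} is a single element $\gb(x)$, and
$\gb(x)\ub^{-w(x)}$ is invariant under the flow. It is therefore a constant
$\cb\in\cC$, and $\psi(x)=\zeta(x)\cb\,\ub^{w(x)}$. This completes the proof of
Theorem~\ref{thm:C}.

Finally, let $X=M_1$ and $\psi^\circ=\zeta\cb$, so that $\nu^\circ$ is the graph
joining of $\psi^\circ$. By Ratner's theorem, $\nu^\circ$ is carried by one
orbit of its stabiliser $L<G_1\times G_2$. Hence $L$ projects onto both factors.
A pair $(\gb,\hb)$ lies in $L$ if and only if
$\psi^\circ(x\gb)=\psi^\circ(x)\hb$ a.e. Since $G_2$ acts faithfully on $M_2$,
the group $L$ is the graph of a continuous surjective homomorphism $\varpi$,
with $\varpi(\ub_1^t)=\ub_2^t$. Thus
$\psi^\circ(\Gamma_1\xb)=\Gamma_2\overline\gb\varpi(\xb)$ a.e.\ for some
$\overline\gb$, and
$\varpi(\Gamma_1)\subset\overline\gb^{-1}\Gamma_2\overline\gb$.

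If $\psi$ is invertible, then on a conull set two points with the same image
under $\psi^\circ$ lie on one orbit. They coincide, because $\phi_2$ is
aperiodic. So the kernel of $\varpi$ acts trivially on $M_1$, and it is
trivial.\qed

\appendix
\section{Estimates for stabilisers}\label{sec:appendix}

Estimates of the type of Proposition~\ref{prop:stab} appear in~\cite{KVW,LW}. We
include a proof. The letters $C,\kappa$ denote positive constants which may
change from line to line.

\begin{lemma}\label{lem:liouville}
  For every $\gamma\in\Gamma\setminus\{\eb\}$ there is a simple ideal $\fg_i$ of
  $\fg$, in which $U$ has a non-zero component, such that
  $\|(\Ad\gamma-1)|_{\fg_i}\|\gg\|\gamma\|^{-C}$.
\end{lemma}

\begin{proof}
  Let $G^+$ be the product of the non-compact simple factors of $G$. It contains
  $\ub^t$, so $\Gamma G^+$ is dense by ergodicity. The kernel of
  $\Gamma\to\Ad G^+$ is finite, normalised by $\Gamma$ and centralised by $G^+$.
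  It is thus central in $G$, hence trivial.

  Write $\Ad G^+$ as a product of groups $G_j$ in each of which $\Gamma$ projects
  to an irreducible lattice $\Gamma_j$. Choose $j$ such that the projection
  $\gamma_j$ of $\gamma$ is non-trivial. By ergodicity, $U$ has a non-zero
  component in some simple ideal $\fg_i$ of $\operatorname{Lie}(G_j)$. If $G_j$
  is simple, the claim follows from the discreteness of $\Gamma_j$.

  Otherwise we use Margulis' arithmeticity theorem~\cite[Chapter~IX]{Ma}. There
  are a number field $F$ and an absolutely simple adjoint $F$-group $\mathbf H$
  such that $\Gamma_j\subset\mathbf H(F)$ is commensurable with the integral
  points, and the simple factors of $G_j$ are the identity components of the
  non-compact groups $\mathbf H(F_v)$, for $v$ archimedean. In an $F$-basis, the
  entries of $\Ad\gamma_j-1$ are not all zero, have bounded denominators, and are
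  $\ll\|\gamma\|$ at every archimedean place. By the product formula, a non-zero
  entry is $\gg\|\gamma\|^{-[F:\mathbb Q]}$ at every such place.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:free}]
  Suppose that $\gamma\ne\eb$ and that $\yb^{-1}\gamma\yb\in\cC$ for a set of
  $\yb$ of positive measure. By analyticity, $\Ad\gamma$ fixes $\Ad(\yb)U$ for
  all $\yb\in G$. It is then the identity on the ideal generated by $U$,
  contradicting Lemma~\ref{lem:liouville}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:stab}]
  Let $v=U\wedge A\wedge\overline U\in\bigwedge^3\fg$ if $\fm\ne0$, and
  $v=U\in\fg$ if $\fm=0$. Then $H$ fixes $v$. Let $V$ be the span of $Gv$.

  Every simple ideal $\fg_i$ in which $U$ has a non-zero component acts
  faithfully on $V$. This is clear if $\fm=0$. If $\fm\ne0$ and $\fg_i$
  annihilated $v$, it would normalise $\fs$. Then $[\fg_i,\fs]$ would be a
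  non-zero ideal of $\fs$ contained in $\fg_i$. This forces $\fs=\fg_i$, a
  contradiction. For $Y\in\fg_i$, the operator $\Ad(\gamma)Y-Y$ on $V$ equals
  $[\gamma-1,Y]\gamma^{-1}$. So Lemma~\ref{lem:liouville} gives
  \begin{equation}\label{eq:lower}
    \|(\gamma-1)|_V\|\gg\|\gamma\|^{-C}\qquad(\gamma\ne\eb).
  \end{equation}

  For endomorphisms $\mathsf T$ of $V$ of norm one, the maps
  $\gb\mapsto\mathsf T\gb v$ form a compact family of non-zero analytic maps.
  Their orders of vanishing on $\overline{B_1}$ are therefore bounded. The
  standard sub-level set estimate gives, for every $\mathsf T\neq0$,
  \begin{equation}\label{eq:sublevel}
    \operatorname{Haar}\{\gb\in B_1:|\mathsf T\gb v|\le\beta\|\mathsf T\|\}
    \ll\beta^\kappa\qquad(\beta>0).
  \end{equation}

  Let $P\ge1$. The measure of the complement of a ball in $M$ decays
  exponentially with the radius~\cite[\S5]{KM}. So, outside a set of measure
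  $\ll P^{-\kappa}$, every $y\in M$ has a lift with $\|\yb\|\le P$. If moreover
  $y\in\cB(R,\rho)$, there is $\gamma\ne\eb$ with $\|\gamma\|\ll P^2R$ and
  $|(\gamma-1)\yb v|\ll P^3\rho$. There are $\ll(PR)^C$ such elements $\gamma$,
  and $\{\|\yb\|\le P\}$ is covered by $\ll P^C$ sets $\yb_jB_1$ with
  $\|\yb_j\|\le P$. Apply~\eqref{eq:sublevel} to each
  $\mathsf T=(\gamma-1)\yb_j$, whose norm is $\gg(PR)^{-C}$ by~\eqref{eq:lower}.
  We obtain
  \[
    \mu(\cB(R,\rho))\ll P^{-\kappa}+(PR)^C\rho^\kappa.
  \]
  Taking $P=\rho^{-\kappa/(2C)}$ completes the proof.
\end{proof}

\begin{thebibliography}{ORW82}

\bibitem[AFR22]{AFR} M.~Artigiani, L.~Flaminio and D.~Ravotti, \emph{On rigidity
properties of time-changes of unipotent flows}, arXiv:2209.01253.

\bibitem[AGY06]{AGY} A.~Avila, S.~Gou\"ezel and J.-C.~Yoccoz, \emph{Exponential
mixing for the Teichm\"uller flow}, Publ. Math. IH\'ES \textbf{104} (2006).

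\bibitem[CHH88]{CHH} M.~Cowling, U.~Haagerup and R.~Howe, \emph{Almost $L^2$
matrix coefficients}, J. Reine Angew. Math. \textbf{387} (1988).

\bibitem[CM93]{CM} D.~Collingwood and W.~McGovern, \emph{Nilpotent orbits in
semisimple Lie algebras}, Van Nostrand Reinhold, 1993.

\bibitem[DKW18]{DKW} C.~Dong, A.~Kanigowski and D.~Wei, \emph{Rigidity of
joinings for some measure preserving systems}, arXiv:1812.05483.

\bibitem[Kat77]{Kat} A.~Katok, \emph{Monotone equivalence in ergodic theory},
Izv. Akad. Nauk SSSR Ser. Mat. \textbf{41} (1977).

\bibitem[KM99]{KM} D.~Kleinbock and G.~Margulis, \emph{Logarithm laws for flows
on homogeneous spaces}, Invent. Math. \textbf{138} (1999).

\bibitem[KS09]{KS} D.~Kelmer and P.~Sarnak, \emph{Strong spectral gaps for
compact quotients of products of $\mathrm{PSL}(2,\R)$}, J. Eur. Math. Soc.
\textbf{11} (2009).

\bibitem[KVW21]{KVW} A.~Kanigowski, K.~Vinhage and D.~Wei, \emph{Kakutani
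equivalence of unipotent flows}, Duke Math. J. \textbf{170} (2021).

\bibitem[LW25]{LW} E.~Lindenstrauss and D.~Wei, \emph{Time change rigidity for
unipotent flows}, arXiv:2502.08081; announced in Math. Res. Rep. \textbf{4}
(2023), 11--22.

\bibitem[Mar91]{Ma} G.~Margulis, \emph{Discrete subgroups of semisimple Lie
groups}, Springer, 1991.

\bibitem[NW26]{NW} H.-H.~Nguyen and D.~Wei, \emph{Rigidity of time changes of
$\mathfrak{sl}_2$-induced unipotent flows on finite volume quotients},
arXiv:2611.15182.

\bibitem[ORW82]{ORW} D.~Ornstein, D.~Rudolph and B.~Weiss, \emph{Equivalence of
measure preserving transformations}, Mem. Amer. Math. Soc. \textbf{37} (1982),
no.~262.

\bibitem[Rat79]{Ra79} M.~Ratner, \emph{The Cartesian square of the horocycle
flow is not loosely Bernoulli}, Israel J. Math. \textbf{34} (1979).

\bibitem[Rat83]{Ra83} M.~Ratner, \emph{Horocycle flows, joinings and rigidity of
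products}, Ann. of Math. \textbf{118} (1983).

\bibitem[Rat86]{Ra86} M.~Ratner, \emph{Rigidity of time changes for horocycle
flows}, Acta Math. \textbf{156} (1986).

\bibitem[Rat87]{Ra87} M.~Ratner, \emph{Rigid reparametrizations and cohomology
for horocycle flows}, Invent. Math. \textbf{88} (1987).

\bibitem[Rat90]{Ra90} M.~Ratner, \emph{On measure rigidity of unipotent
subgroups of semisimple groups}, Acta Math. \textbf{165} (1990), 229--309.

\bibitem[Rat91]{Ra91} M.~Ratner, \emph{On Raghunathan's measure conjecture},
Ann. of Math. \textbf{134} (1991), 545--607.

\bibitem[Tan22]{Ta22} S.~Tang, \emph{New time-changes of unipotent flows on
quotients of Lorentz groups}, J. Mod. Dyn. \textbf{18} (2022), 13--67.

\bibitem[Tan23]{Ta23} S.~Tang, \emph{Rigidity of joinings for time changes of
unipotent flows on quotients of Lorentz groups}, Ergodic Theory Dynam. Systems
\textbf{43} (2023), 3796--3860.

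\bibitem[Wit85]{Wi} D.~Witte, \emph{Rigidity of some translations on homogeneous
spaces}, Invent. Math. \textbf{81} (1985).

\bibitem[Zim84]{Zi} R.~Zimmer, \emph{Ergodic theory and semisimple groups},
Birkh\"auser, 1984.

\end{thebibliography}

\end{document}
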